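\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\ww}{\mathfrak{w}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}

\title[Huygens' principle in rank one]
{The shifted wave equation\\ and Huygens' principle\\
on solvable groups of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all rank one solvable Lie groups of Iwasawa type on which
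a shifted wave equation
\[
\partial_t^2u(x,t)=(\Delta_x+\kappa)\,u(x,t)
\]
obeys Huygens' principle. Besides the real hyperbolic and Damek--Ricci
spaces of odd dimension, the list contains new homogeneous manifolds,
which are neither symmetric, nor harmonic, nor Einstein. They appear in
dimension $7$, some of them have strictly negative curvature, and in
dimension $11$ they form continuous families.
\end{abstract}

\section{Introduction}

In his lectures \cite{Ha}, Hadamard asked which wave equations transmit
sharp signals. On a complete Riemannian manifold, the shifted wave
equation
\begin{equation}\label{wave}
\partial_t^2u(x,t)=(\Delta_x+\kappa)\,u(x,t)\qquad(\kappa\in\R)
\end{equation}
is said to obey \emph{Huygens' principle} if smooth Cauchy data
supported in a ball $B(x_0,R)$ always produce a solution supported in
the shell
\[
|t|-R\le d(x,x_0)\le|t|+R.
\]
For a suitable $\kappa$, this holds on Euclidean and real hyperbolic
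spaces of odd dimension $\ge3$ (see \cite{LP,G}), and on noncompact
symmetric spaces of odd dimension with even multiplicities (see
\cite{OS,BOS,CV,He}). Noguchi \cite{N} found that it holds on odd
dimensional Damek--Ricci spaces, most of which are not symmetric
\cite{DR}. Anker, Martinot, Pedon and Setti \cite{AMPS} explained this
through \'Asgeirsson's theorem and the dual Abel transform, and Brammen
\cite{Br} extended their method to harmonic manifolds. To our knowledge,
every homogeneous Riemannian example known so far is locally a product
of symmetric spaces and Damek--Ricci spaces.

Damek--Ricci spaces belong to a much larger class, the solvable groups
$S=N\rtimes\R$ of rank one and of Iwasawa type. Here $N$ is a nilpotent
group of any step, on which $\R$ acts through a positive definite
symmetric derivation $D$. In this work we solve Hadamard's problem for
\eqref{wave} on all these groups. Scale the metric so that the largest
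eigenvalue of $D$ is $1$. Let $\z$ be the corresponding eigenspace, let
$\vv=\z^\perp$, and define skew-symmetric maps $J_\zeta$ of $\vv$ by
\[
\langle J_\zeta X,X'\rangle=\langle\zeta,[X,X']\rangle\qquad(\zeta\in\z).
\]
We show in Theorem \ref{main} that Huygens' principle holds if and only
if $\kappa=\frac14(\tr D)^2$, $\dim\z$ is even, $D=\frac12$ on $\vv$,
and
\begin{equation}\tag{H}\label{H}
\begin{gathered}
(J_\omega^2+1)\,(4J_\omega^2+1)=0\quad\text{and}\quad
\dim\ker(4J_\omega^2+1)\in4\Z\\
\text{for every unit vector }\omega\in\z.
\end{gathered}
\end{equation}
Damek--Ricci spaces correspond to $J_\omega^2=-1$. The second factor in
\eqref{H} gives new spaces. For instance, halving the bracket of $N$ in
an odd dimensional Damek--Ricci space preserves Huygens' principle,
although the metric is no longer Einstein. Moreover \eqref{H} has
continuous families of solutions. Thus Huygens' principle neither forces
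a homogeneous manifold to be built from symmetric and harmonic ones, nor
makes it rigid.

The approach of \cite{AMPS} by spherical means is not available on the
new spaces, and we combine other tools. Our formula for the resolvent
rests on Mehler's formula for two-step groups \cite{Cy} and on the
reduction to a Morse potential, which Matsumoto \cite{Ma} used for
symmetric spaces. The classification rests on the fact that the
expansion of geometrical optics does not terminate at a fold caustic
(compare \cite{Lu}), which we apply to \emph{complex} geodesics. For
potentials on Minkowski space, complex singularities of the Hadamard
coefficients were exploited in \cite{BV,CFV}. Isospectral families of
maps $J$, such as those solving \eqref{H}, are familiar from the work of
Gordon and Wilson \cite{GW}. We do not treat groups of higher rank, nor
metrics for which $D$ is not symmetric.

Section \ref{S2} introduces the groups and computes the resolvent in the
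two-step case. Section \ref{S3} deals with Huygens' principle in that
case and describes the new examples. In Section \ref{S4} we rule out all
other groups.

\section{Analysis on solvable groups of rank one}\label{S2}

Let $\n\ne0$ be a nilpotent Lie algebra with an inner product, $N$ the
associated simply connected group, and $D$ a positive definite symmetric
derivation of $\n$. We call the eigenvalues $\mu$ of $D$ the
\emph{exponents}. The eigenspaces satisfy
$[\n_\mu,\n_\nu]\subset\n_{\mu+\nu}$. The group $S=N\rtimes\R$ has
product and left-invariant metric
\[
(h,z)(h',z')=(h\cdot e^{zD}h',\,z+z'),\qquad
dz^2+|e^{-zD}h^{-1}dh|^2 .
\]
We write $n=\dim S$, $Q=\tr D$ and $|x|=d(x,e)$. Dividing $D$ and the
bracket by $\mu>0$ amounts to multiplying the metric by $\mu^2$. Unless
otherwise stated, the largest exponent is $1$. We keep the notation
$\z,\vv,J_\zeta$ of the introduction, and we set $k=\dim\z$ and
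$m=\dim\vv$.

Let $(e_i)$ be an orthonormal basis of eigenvectors of $D$, viewed as
left-invariant vector fields on $N$. Then
\begin{equation}\label{conj}
e^{-\frac Q2z}\circ\bigl(\Delta+\tfrac{Q^2}4\bigr)\circ e^{\frac Q2z}
=\partial_z^2+\sum\nolimits_i e^{2\mu_iz}e_i^2 .
\end{equation}
The right hand side is nonpositive on $L^2(dh\,dz)$. It has $0$ in its
spectrum, as one sees on functions spread over long intervals near
$z=-\infty$. Hence the spectrum of $-\Delta$ starts at $Q^2/4$.

Let $K(t,x)$ be the solution of \eqref{wave} with data $(0,\delta_e)$.
Huygens' principle means that $K$ is supported on the cone $|t|=|x|$.
For $\kappa=Q^2/4$ and $\lambda>0$, the Laplace transform
\[
G_\lambda(x)=\int_0^\infty e^{-\lambda t}K(t,x)\,dt
\]
is the kernel of $(\lambda^2-\Delta-Q^2/4)^{-1}$. It is positive and
real analytic off $e$. We denote by $\Theta(r,v)$ the volume density in
geodesic polar coordinates about $e$.

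\begin{lemma}\label{hadamard}
Assume that \eqref{wave} obeys Huygens' principle on $S$. Then
$\kappa=Q^2/4$ and $n=2\ell+3$ is odd. For small $r=|x|>0$,
\begin{equation}\label{finite}
G_\lambda(x)=e^{-\lambda r}\sum\nolimits_{j=0}^{\ell}\lambda^{\ell-j}u_j(x),
\end{equation}
where the $u_j$ are analytic, $u_0$ is a nonzero multiple of
$\Theta^{-1/2}$, and
\begin{equation}\label{transport}
2\,\Theta^{-\frac12}\,\partial_r\bigl(\Theta^{\frac12}u_{j+1}\bigr)
=(\Delta+\kappa)\,u_j\quad(0\le j\le\ell),\qquad u_{\ell+1}=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $0\ne f\in C_c^\infty(S)$, and let $\mathsf m$ be its spectral
measure for $-\Delta$. The function
$t\mapsto\int\cos(t\sqrt{y-\kappa})\,d\mathsf m(y)$ has compact support.
Therefore $\mathsf m$ does not charge $(-\infty,\kappa)$, and it has a
nonzero entire density in the variable $\sqrt{y-\kappa}$. So the
spectrum starts at $\kappa$.

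The rest is Hadamard's classical criterion \cite{Ha,G}. The local
expansion of $K$ vanishes inside the cone only if $n$ is odd. It then
reduces to $\sum_j u_j(x)\,\delta^{(\ell-j)}(t-|x|)$ for $t>0$ and small
$|x|>0$. This gives \eqref{finite}. Inserting \eqref{finite} into
$(\Delta+\kappa-\lambda^2)G_\lambda=0$ gives \eqref{transport}.
\end{proof}

We say that $S$ is a \emph{two-step group} if $D=\frac12$ on $\vv$. We
then write $x=(X,Y,z)$ for $(\exp(X+Y),z)$, and $Q=\frac m2+k$. For a
unit vector $\omega\in\z$ and $s>0$, set $|J_\omega|=(-J_\omega^2)^{1/2}$
and
\begin{align*}
A(s,\omega)&=\det\Bigl(\frac{|J_\omega|\sinh s}{\sinh(s|J_\omega|)}\Bigr)^{1/2},\\
\Phi(s,\omega)&=\cosh\tfrac z2\cosh s
+e^{-\frac z2}\sinh s\,\Bigl\{\tfrac18
\bigl\langle|J_\omega|\coth(s|J_\omega|)X,X\bigr\rangle
-\tfrac i2\langle\omega,Y\rangle\Bigr\}.
\end{align*}
Define a holomorphic function $F_\lambda$ on $\{\operatorname{Re}c>1\}$
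by
\begin{equation}\label{F}
F_\lambda(c)=\int_0^\infty e^{-\rho c}I_{2\lambda}(\rho)\,d\rho,
\qquad\text{that is,}\quad
F_\lambda(\cosh w)=\frac{e^{-2\lambda w}}{\sinh w}.
\end{equation}
Each derivative $F_\lambda^{(j)}(\cosh w)$ is $e^{-2\lambda w}$ times a
polynomial of degree $j$ in $\lambda$.

\begin{theorem}\label{resolvent}
Let $S$ be a two-step group with $m$ and $k$ even, and let $M=Q-1$. For
$\lambda>0$ and $z\neq0$,
\begin{equation}\label{G}
G_\lambda(x)=c_0\int_0^\infty ds\,(\sinh s)^{k-1}\int_{|\omega|=1}d\omega\;
A(s,\omega)\,F_\lambda^{(M)}\bigl(\Phi(s,\omega)\bigr),
\end{equation}
where $c_0=(-1)^M2^{-Q}(2\pi)^{-k}(4\pi)^{-m/2}$. The right hand side is
holomorphic in $Y$ near $0$.
\end{theorem}

\begin{proof}
Take the Fourier transform in $Y$, at the frequency $\rho\omega$. The
operator \eqref{conj} minus $\lambda^2$ becomes $e^z(L_1+L_2)$, where
$L_1$ is the twisted Laplacian on $\vv$ and
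\[
L_2=e^{-z}(\partial_z^2-\lambda^2)-\rho^2e^z .
\]
The operators $L_1$ and $L_2$ commute. By Mehler's formula \cite{Cy},
the heat kernel of $L_1$ at time $s/\rho$, with pole $X=0$, is
\[
\Bigl(\frac\rho{4\pi\sinh s}\Bigr)^{\frac m2}A(s,\omega)\,
e^{-\frac\rho4\langle|J_\omega|\coth(s|J_\omega|)X,X\rangle}.
\]
In the variable $2e^{z/2}$, $L_2$ is a planar harmonic oscillator with
angular momentum $2\lambda$. Its heat kernel at time $s/\rho$, with
respect to $e^zdz$ and with pole $z=0$, is
\[
\frac\rho{\sinh s}\;e^{-\rho(1+e^z)\coth s}\,
I_{2\lambda}\Bigl(\frac{2\rho\,e^{z/2}}{\sinh s}\Bigr).
\]
The Fourier transform of $e^{-Qz/2}G_\lambda$ is the integral of the
product of these kernels against $ds/\rho$. Invert the Fourier transform
in polar coordinates, and take $2\rho e^{z/2}/\sinh s$ as new radial
variable. Differentiating \eqref{F} $M$ times, we obtain \eqref{G}.

All integrals converge absolutely. Indeed
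$\operatorname{Re}\Phi\ge\cosh\frac z2\cosh s$, we have
$A=\mathrm O(e^{ms/2})$, and
$F^{(M)}_\lambda(c)=\mathrm O((\operatorname{Re}c)^{-2\lambda-1-M})$.
These bounds persist, up to constants, for small complex $Y$.
\end{proof}

\begin{remark}
The degenerate case $m=0$ is the real hyperbolic space $H^{k+1}(\R)$.
For $k=2$, formula \eqref{G} gives the familiar expression
$G_\lambda(x)=e^{-\lambda|x|}/(4\pi\sinh|x|)$.
\end{remark}

\section{The shifted wave equation on two-step groups}\label{S3}

\begin{theorem}\label{twostep}
Let $S$ be a two-step group with $m$ and $k$ even, and let
$\kappa=Q^2/4$. Then \eqref{wave} obeys Huygens' principle if and only
if \eqref{H} holds. In that case
\begin{equation}\label{poly}
G_\lambda(x)=e^{-\lambda|x|}P_x(\lambda)\qquad(x\ne e),
\end{equation}
where $P_x$ is a polynomial.
\end{theorem}

\begin{proof}[Proof of sufficiency]
Assume \eqref{H}. The dimension $4p$ of $\ker(4J_\omega^2+1)$ does not
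depend on $\omega$, and $\Pi_\omega=-\frac13(4J_\omega^2+1)$ is the
orthogonal projection onto $\ker(J_\omega^2+1)$. We have
\[
A=\Bigl(\frac{1+\cosh s}2\Bigr)^{p},\qquad
\sinh s\,|J_\omega|\coth(s|J_\omega|)=1+\frac{1+\Pi_\omega}2\,(\cosh s-1).
\]

\emph{Step 1.} Let $z\ne0$ and $Y=i\eta$, with $\eta\in\z$ small. Then
$\Phi$ is real:
\[
\Phi=c_*+\alpha(\omega)(\cosh s-1)+\beta(\omega)\sinh s .
\]
Here $c_*>1$ is a constant, $\alpha\ge1$ is a quadratic form in
$\omega$, and $\beta$ is a small linear form. Regard $(s,\omega)$ as
polar coordinates on $H^k(\R)$. Since
$\cosh s-1=\sinh^2s/(1+\cosh s)$, the function $\Phi$ is real analytic
on $H^k(\R)$. For $\eta=0$ it is proper, and its only critical point is
a nondegenerate minimum. This remains true for small $\eta$. Let $c_1>1$
be the minimum value. Then
\[
\V(c)=\int_{\Phi<c}A\,(\sinh s)^{k-1}\,ds\,d\omega
\]
is analytic on $(c_1,\infty)$. We claim that $\V$ is a polynomial of
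degree $\le M$ there.

It suffices to consider $c>c_*$. Each ray then meets $\{\Phi=c\}$
exactly once. Let $y_+$ and $y_-$ be the values of $\cosh s$ at the
intersections with the opposite rays $\omega$ and $-\omega$. Then
\[
\V(c)=\tfrac12\int_{|\omega|=1}\{\phi(y_+)+\phi(y_-)\}\,d\omega,\qquad
\phi(y)=\int_1^y\Bigl(\frac{1+t}2\Bigr)^p(t^2-1)^{\frac k2-1}dt .
\]
As $k$ is even, $\phi$ is a polynomial, of degree $p+k-1\le M$. As
$\alpha$ is even and $\beta$ is odd, $y_\pm$ are the two roots of
\[
(\alpha y-\alpha+c_*-c)^2=\beta^2(y^2-1).
\]
Their sum and their product are polynomials in $c$ of degree $1$ and
$2$. So $\phi(y_+)+\phi(y_-)$ is a polynomial in $c$ of degree at most
$\deg\phi$, which proves the claim.

Integrating by parts $M$ times in \eqref{G}, we get
\begin{equation}\label{parts}
G_\lambda=c_0\int_{c_1}^\infty\V'(c)\,F_\lambda^{(M)}(c)\,dc
=c_0\sum_{j=1}^M(-1)^j\,\V^{(j)}(c_1)\,F_\lambda^{(M-j)}(c_1).
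\end{equation}
Hence $(\partial_\lambda+T)^MG_\lambda=0$ for all $\lambda>0$, where
$\cosh\frac T2=c_1$ and $T>0$.

\emph{Step 2.} For each $\lambda>0$, view
$(\partial_\lambda+T)^MG_\lambda(x)$ as a polynomial in $T$. Its leading
coefficient is $G_\lambda(x)$. As long as these leading coefficients are
nonzero, finitely many such polynomials have a common root if and only
if certain resultants vanish. The resultants are analytic functions of
$x$. By Step 1 they vanish when $z\neq0$ and $Y$ is small and imaginary.
They vanish therefore on an open subset of $S$, and then on all of
$S\smallsetminus\{e\}$.

Fix $x\ne e$. Each of our polynomials has finitely many roots, so they
all have a common root $T$. Thus $G_\lambda(x)=e^{-\lambda T}P_x(\lambda)$
with $\deg P_x<M$. Positivity forces $T$ to be real. Varadhan's formula
\cite{V} gives $\lambda^{-1}\log G_\lambda(x)\to-|x|$ as
$\lambda\to\infty$. So $T=|x|$, and \eqref{poly} holds.

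\emph{Step 3.} The coefficients of $P_x$ are continuous in $x\ne e$, by
interpolation. Inverting the Laplace transform, we find
\[
K(t,x)=P_x(\partial_t)\,\delta(t-|x|)\qquad(t>0,\ x\ne e).
\]
In the region $t>|x|$, $K$ is thus a solution of \eqref{wave} supported
on the line $x=e$. A nonzero distribution supported on this line has
conormal directions in its wave front set, and those are not
characteristic. Hence $K=0$ for $t>|x|$.
\end{proof}

\begin{proof}[Proof of necessity]
Let $H$ be a homogeneous polynomial on $\z$ of even degree $l$, and set
\[
V_H(\cosh s)=(\sinh s)^{k-2+l}\int_{|\omega|=1}H(\omega)\,A(s,\omega)\,d\omega .
\]
The function $V_H$ is analytic on $[1,\infty)$, and its derivatives grow
at most polynomially. Apply $H(\partial_Y)$ to \eqref{G} at $X=Y=0$,
with $z>0$ small. Up to a nonzero factor independent of $\lambda$, the
result is
\[
\int_1^\infty V_H(y)\,F_\lambda^{(M+l)}(y\cosh\tfrac z2)\,dy .
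\]
By Lemma \ref{hadamard}, this is $e^{-\lambda z}$ times a polynomial in
$\lambda$. For large $\lambda$, integrate by parts $M+l$ times. The
boundary terms have the same form. The remaining term is a nonzero
multiple of
\[
\int_{z/2}^\infty V_H^{(M+l)}\Bigl(\frac{\cosh w}{\cosh(z/2)}\Bigr)\,
e^{-2\lambda w}\,dw,
\]
which is $\mathrm o(e^{-\lambda z})$ as $\lambda\to\infty$. So this term
vanishes identically, and $V_H$ is a polynomial.

Now $A$ is holomorphic in $\operatorname{Re}s>0$, and even and
continuous in $\omega$. We have just shown that
$A(s+2\pi i,\cdot)-A(s,\cdot)$ is orthogonal to all even polynomials on
the sphere. Hence, for each $\omega$, the meromorphic function
\[
A(s,\omega)=\prod_{j=1}^{m/2}\frac{\sigma_j\sinh s}{\sinh\sigma_js}
\]
is $2\pi i$-periodic. Here $\pm i\sigma_j$, with $\sigma_j\ge0$, are the
eigenvalues of $J_\omega$, and a factor with $\sigma_j=0$ means
$\sinh s/s$.

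Since $A(2\pi i,\omega)=A(0,\omega)=1$, every $2\sigma_j$ is a positive
integer. The sphere being connected, $A$ does not depend on $\omega$.
Taking $H=1$, we see that $A$ has no pole off $i\pi\Z$. If the largest
$\sigma_j$ exceeded $1$, there would be a pole at $i\pi/\sigma_j$. So
each $\sigma_j$ equals $1$ or $\frac12$. Finally
$A=(\cosh\frac s2)^{q}$ with $2q=\dim\ker(4J_\omega^2+1)$, and
periodicity forces $q$ to be even.
\end{proof}

Let us turn to examples. On a two-step group, the Ricci operator
preserves $\R\partial_z$, $\vv$ and $\z$. If $(\omega_i)$ is an
orthonormal basis of $\z$ and $\omega$ is a unit vector, the standard
formulae give
\begin{equation}\label{ric}
\begin{gathered}
\Ric(\partial_z,\partial_z)=-\tfrac m4-k,\qquad
\Ric(\omega,\omega)=-Q-\tfrac14\tr J_\omega^2,\\
\Ric|_\vv=-\tfrac Q2+\tfrac12\sum\nolimits_iJ_{\omega_i}^2 .
\end{gathered}
\end{equation}
Under \eqref{H}, the first two values differ by $3p/4$. So $S$ is not
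Einstein when $p>0$, and in particular it is not harmonic. The group $S$
is Gromov hyperbolic, since it carries a negatively curved
left-invariant metric \cite{Hei}. It is therefore not a Riemannian
product, and for $p>0$ it is not symmetric either.

\begin{corollary}\label{half}
Let $N$ be a group of Heisenberg type whose center has even dimension.
Divide its bracket by $2$, and let $S$ be the resulting two-step group.
Then $S$ has strictly negative sectional curvature, is not Einstein, and
satisfies Huygens' principle.
\end{corollary}

\begin{proof}
We have $4J_\omega^2=-1$, and $m\in4\Z$ because $k\ge2$. So \eqref{H}
holds with $p>0$, and only the curvature remains to be checked. Every
tangent plane has an orthonormal basis $X+Y+a\partial_z$, $X'+Y'$. By
the Gauss and Codazzi equations for $N\subset S$, its curvature is
\[
-\tfrac34\,\bigl|[X,X']+aY'\bigr|^2-\tfrac{a^2}4+\Sigma,
\]
where
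\begin{align*}
\Sigma={}&\tfrac14\,|J_YX'-J_{Y'}X|^2-\langle[J_Y,J_{Y'}]X,X'\rangle\\
&-\tfrac14\,|X\wedge X'|^2-\tfrac12\,|X\otimes Y'-X'\otimes Y|^2-|Y\wedge Y'|^2 .
\end{align*}
The quantity $\Sigma$ depends only on the bivector
$(X+Y)\wedge(X'+Y')$, so we may estimate it assuming $Y\perp Y'$. As
$\|J_\zeta\|=\frac12|\zeta|$, its first two terms are at most
$\frac18|X\otimes Y'-X'\otimes Y|^2$ and
$\frac12|X\wedge X'|\,|Y\wedge Y'|$. Hence $\Sigma<0$ unless the
bivector vanishes, in which case $\Sigma=0$ and $a\ne0$.
\end{proof}

\begin{remark}
The smallest case is $m=4$, $k=2$, $n=7$, where $N$ is the complex
Heisenberg group. Set
\[
b=\tfrac1{16}e^{-\frac z2}|X|^2,\qquad \alpha=\cosh\tfrac z2+b,\qquad
\varrho=\bigl(\alpha^2+\tfrac14e^{-z}|Y|^2\bigr)^{1/2}.
\]
Then \eqref{parts} yields $\cosh\frac{|x|}2=\varrho+b$ and
\[
G_\lambda(x)=\frac1{1024\,\pi^3}\Bigl\{\frac{\varrho+\alpha}{\varrho^2}\,
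F_\lambda''(\varrho+b)-\frac\alpha{\varrho^3}\,F_\lambda'(\varrho+b)\Bigr\}.
\]
This kernel is not radial. One may also halve the bracket on a Clifford
submodule of $\vv$ only; condition \eqref{H} still holds.
\end{remark}

\begin{corollary}\label{family}
In dimension $11$ there is a continuous one-parameter family of pairwise
nonhomothetic, irreducible, homogeneous Riemannian manifolds which
satisfy Huygens' principle.
\end{corollary}

\begin{proof}
For $\frac12\le\gamma\le\frac1{\sqrt2}$, set
\[
l_1=\tfrac1{2\gamma},\qquad
l_2=\bigl(\tfrac54-l_1^2-\gamma^2\bigr)^{1/2},\qquad l_3=\gamma .
\]
Take $\vv=\C^4$, $\z=\C$ and $J_\zeta=\zeta L-\bar\zeta L^*$, where
$Le_j=l_je_{j+1}$ for $j\le3$ and $Le_4=0$. For $|\omega|=1$, the
diagonal matrix $(\omega^j)$ conjugates $J_1$ to $J_\omega$. The
characteristic polynomial of $J_1$ over $\C$ is
\[
t^4+(l_1^2+l_2^2+l_3^2)\,t^2+l_1^2l_3^2=(t^2+1)(t^2+\tfrac14).
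\]
So \eqref{H} holds with $p=1$.

By \eqref{ric}, the Ricci operator equals $-4$ on $\R\partial_z$,
$-\frac{19}4$ on $\z$, and $-3-LL^*-L^*L$ on $\vv$. Its trace does not
depend on $\gamma$, while its largest eigenvalue is $-3-\gamma^2$. Hence
no two of these spaces are homothetic.
\end{proof}

\section{Complex caustics and the classification}\label{S4}

We now allow $S$ to be any group as in Section \ref{S2}. In exponential
coordinates the metric is entire and everywhere nondegenerate, so we may
consider complex geodesics. Let $\Exp(r,v)$ be the point at time $r$ on
the geodesic issued from $e$ with unit velocity $v$. Let $\A(r,v)$ be
the differential of $\Exp$ in $v$, written in a parallel orthonormal
frame, so that $\Theta=\det\A$. A complex point $(r,v)$ is a \emph{fold}
of $\Exp$ if $\Theta=0$ and $\partial_r\Theta\ne0$ at this point, and if
$d\Theta$ does not vanish on the kernel of $d\Exp$.

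\begin{lemma}\label{fold}
Assume that Huygens' principle holds. Let $v_*$ be a real unit vector,
whose geodesic continues holomorphically along a path from $0$ to
$r_*\in\C$. Then the resulting branch of $\Exp$ has no fold near
$(r_*,v_*)$.
\end{lemma}

\begin{proof}
We may deform the path so that it starts along the positive axis and
avoids the zeros of $\Theta$ before its end. The equations
\eqref{transport} are linear differential equations in $r$. So the $u_j$
continue along the path, for all $v$ near $v_*$, and the identity
$(\Delta+\kappa)u_\ell=0$ persists.

Suppose that there is a fold near $(r_*,v_*)$. Around it, the zero set
of $\Theta$ is a graph $r=r_0(v)$. Put $y=r-r_0(v)$, and let $\eta(v)$
span the kernel of $\A$ on $y=0$. The fold condition says that
$\partial_\eta r_0\ne0$. As $\A^{\!\top}\partial_r\A$ is symmetric, the
vector $\eta'=(\partial_r\A)\eta$ is orthogonal to the range of $\A$. As
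the zero of $\Theta$ is simple, $\eta'$ is not in this range. Therefore
$\eta'\cdot\eta'\ne0$, and
\[
(\A^{\!\top}\A)^{-1}=\frac{\eta\otimes\eta}{(\eta'\cdot\eta')\,y^2}+\mathrm O(y^{-1}).
\]
In polar coordinates,
\[
\Delta=\Theta^{-1}\partial_r\,\Theta\,\partial_r
+\Theta^{-1}\operatorname{div}_v\Theta\,(\A^{\!\top}\A)^{-1}\nabla_v .
\]
Hence, for $q>0$,
\[
(\Delta+\kappa)\bigl(\gamma(v)\,y^{-q}\bigr)
=q(q+2)\,\varpi\,\gamma\,y^{-q-4}+\mathrm O(y^{-q-3}),\qquad
\varpi=\frac{(\partial_\eta r_0)^2}{\eta'\cdot\eta'}\ne0 .
\]

By induction on \eqref{transport}, each $u_j$ is $y^{-1/2}$ times a
polynomial in $\log y$, whose coefficients are meromorphic with poles
only on $y=0$. Its leading term is $\gamma_j\,y^{-q_j}$, where
$q_j=3j+\frac12$, $\gamma_0\ne0$ and
\[
(1-2q_{j+1})\,\gamma_{j+1}=q_j(q_j+2)\,\varpi\,\gamma_j .
\]
So $\gamma_\ell\ne0$, and $(\Delta+\kappa)u_\ell$ has a nonzero leading
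term. This is a contradiction.
\end{proof}

We shall locate folds with generating functions. Say that a holomorphic
function $\Psi(\xi,w)$, with $w\in\C$, \emph{has a fold} at some point
if its Hessian in $\xi$ has there a one-dimensional kernel $\C\eta$,
with
\[
\partial_\eta^3\Psi\ne0\qquad\text{and}\qquad\partial_\eta^2\partial_w\Psi\ne0 .
\]
Equivalently, the Hessian determinant vanishes, while its derivatives
along $\eta$ and $w$ do not. Folds persist under small holomorphic
perturbations, and real folds persist under small real ones. They are
not affected by linear changes of $\xi$, by rescaling $w$ or $\Psi$, or
by adding functions which are affine in $\xi$.

In the next two lemmas we only assume that $1$ is an exponent and that
all exponents are $<2$. Then $\n_1$ is abelian. Let $\ww=\n_1^\perp$.
For $\xi\in\n_1$, set $g=(1-|\xi|^2)^{1/2}$, and define endomorphisms
$E,J$ of $\ww$, linear in $\xi$, by
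\[
EW=[W,\xi],\qquad\langle JW,W'\rangle=\langle\xi,[W,W']\rangle .
\]
Fix $0<\nu<1$, and put $\tau=\nu+1$ and $\uu=\n_\nu\oplus\n_\tau$. The
map $E$ sends $\n_\nu$ to $\n_\tau$, and $J$ sends $\n_\nu$ to
$\n_{1-\nu}$. Both vanish on the eigenspaces with exponent $>1$. Thus
$\uu$ is stable under $E$, $E^\top$ and $J^2$. With
$\vartheta=\xi\cdot\partial_\xi$, consider the Riccati equation
\begin{equation}\label{riccati}
g\,\vartheta R+R^2-g\,(DR+RD)+RE+E^\top R-J^2=0,\qquad R(0)=2D,
\end{equation}
for $R(\xi)\in\operatorname{End}\uu$. It has a unique formal solution,
since $jR_j+DR_j+R_jD$ is determined by terms of lower degree. Here and
below, a subscript $j$ denotes the Taylor term of degree $j$ in $\xi$.
By uniqueness, $R$ is real and symmetric.

\begin{lemma}\label{nofold}
The series $R$ converges near $0$. If Huygens' principle holds, there is
$\varepsilon_0>0$ such that, for every $U\in\uu$, the function
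\[
\Psi(\xi,w)=\langle R(\xi)U,U\rangle+w\,g(\xi)
\]
has no real fold with $|\xi|<\varepsilon_0$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Parametrize the nearly vertical geodesics issued from $e$
by their height $z$. If $P\in\n$ is the left-trivialized momentum and
$\Gamma=(1-|e^{zD}P|^2)^{1/2}$, they satisfy
\[
h^{-1}h'=\Gamma^{-1}e^{2zD}P,\qquad
\langle P',Z\rangle=\langle P,[h^{-1}h',Z]\rangle\quad(Z\in\n).
\]
By the first variation formula, their length $r$ satisfies
$dr=\Gamma\,dz+\langle P,h^{-1}dh\rangle$.

Write $h=\exp V\exp W$, with $V\in\n_1$ and $W\in\ww$, and let $p$ be
the $\ww$-component of $P$. Then
\[
\langle P,h^{-1}dh\rangle=\langle\xi,dV\rangle+\langle\tilde p,dW\rangle,
\qquad\tilde p=p-\tfrac12JW+\mathrm O(|W|^2+|p|^2).
\]
The momentum $\xi\in\n_1$ is conserved, because translating $V$ is an
isometry. If $p(0)=0$, the geodesic stays in $W=0$, and $\Gamma$ equals
$g_z=g(e^z\xi)$. Along such a geodesic, the linearized equations are
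\begin{equation}\label{lin}
g_zW'=e^{2zD}p+e^{2z}EW,\qquad g_z\,p'=Je^{2zD}p-e^{2z}E^\top p .
\end{equation}

For small $\xi$, continue the geodesics along the segment from $z=0$ to
$z=i\pi$. When $\xi=0$, the solution of \eqref{lin} with $W(0)=0$
satisfies
\[
W(i\pi)=(2D)^{-1}(e^{2\pi iD}-1)\,p(0).
\]
This map is invertible, as no exponent on $\ww$ is an integer. So, for
small $\xi$, we may use $(\xi,W,z)$ instead of $(r,v)$ as coordinates
near $W=0$, $z=i\pi$. The function $\mathcal S=r-\langle\xi,V\rangle$
satisfies
\[
d\mathcal S=\Gamma\,dz-\langle V,d\xi\rangle+\langle\tilde p,dW\rangle .
\]
Thus $\Exp$ is the map $(\xi,W,z)\mapsto(-\partial_\xi\mathcal S,W,z)$,
and $\Theta$ is a nonvanishing multiple of
$\det\partial_\xi^2\mathcal S$. Moreover
\begin{equation}\label{action}
\mathcal S=\int_0^zg_t\,dt+\tfrac12\langle p,W\rangle+\mathrm O(|W|^3),
\end{equation}
where $p$ is the final value of the solution of \eqref{lin} going from
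$0$ to $W$.

\emph{Step 2.} Let us compute $\langle p,W\rangle$ when $z=i\pi$ and
$W\in\uu$. Consider the following system for $\uu$-valued functions:
\begin{equation}\label{aux}
g_zB'=e^{2zD}C+e^{2z}EB,\qquad g_zC'=e^{2(1-\nu)z}J^2B-e^{2z}E^\top C .
\end{equation}
For the unknowns $e^{-2zD}B$ and $C$, it has a regular singular point at
$e^{2z}=0$. It has exactly one solution which is holomorphic in $e^{2z}$
for each prescribed value of $C$ at this point, and this solution
extends to $|e^{z}\xi|<1$. For these solutions,
\[
C(z+i\pi)=C(z),\qquad B(z+i\pi)=e^{2\pi i\nu}B(z).
\]
If $\xi=0$, then $C(0)=2DB(0)$. So for small $\xi$ we have
$C(0)=R(\xi)B(0)$, where $R$ is analytic and $R(0)=2D$. A translation in
$z$ shows that $e^{zD}C(z)=R(e^z\xi)\,e^{-zD}B(z)$. Differentiating at
$z=0$, we obtain \eqref{riccati}.

The function $e^{2zD}JB$ is $e^{2z}$ times a holomorphic function of
$e^{2z}$. Hence all solutions $\widetilde B$ of
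\[
g_z\widetilde B'=e^{2zD}JB+e^{2z}E\widetilde B
\]
are $i\pi$-periodic. Choose the one with $\widetilde B(0)=-B(0)$. Since
$JE=0$ and $E^\top J=0$, the pair $W=B+\widetilde B$, $p=C+JB$ solves
\eqref{lin}. It satisfies
\[
W(0)=0,\qquad W(i\pi)=(e^{2\pi i\nu}-1)B(0),\qquad
p(i\pi)=C(0)+e^{2\pi i\nu}JB(0).
\]
As $J$ is skew-symmetric, we conclude that
\[
\langle p,W\rangle=(e^{2\pi i\nu}-1)^{-1}\langle R(\xi)W,W\rangle
\qquad(z=i\pi,\ W\in\uu).
\]

\emph{Step 3.} Let $\chi=2(e^{2\pi i\nu}-1)$. We have
$\int_0^{i\pi}g_t\,dt=i\pi$ and $g_{i\pi}=g$. So \eqref{action} gives
\[
\chi\,\varepsilon^{-2}\bigl\{\mathcal S(\xi,\varepsilon U,\,i\pi+\varepsilon^2w/\chi)-i\pi\bigr\}
\longrightarrow\Psi(\xi,w)\qquad(\varepsilon\to0),
\]
locally uniformly for complex $(\xi,w)$.

Suppose that $\Psi$ has a fold at a real point with $\xi$ small. For
small $\varepsilon$, the function
$(\xi,z)\mapsto\mathcal S(\xi,\varepsilon U,z)$ then has a fold nearby.
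Let $\eta$ be a normalized kernel vector. We have
$\partial_\eta^3\mathcal S\ne0$, and
$\partial_\eta^2\partial_z\mathcal S$ stays away from $0$ as
$\varepsilon\to0$. Along the geodesic flow $\xi$ is constant, and the
variation of $W$ contributes only $\mathrm O(\varepsilon^2)$ to the
derivative of $\partial_\eta^2\mathcal S$. Hence $\partial_r\Theta\ne0$,
and we have found a fold of $\Exp$. As $\varepsilon\to0$, it tends to a
point on the continuation of a real geodesic. This contradicts Lemma
\ref{fold}.
\end{proof}

Write $R=\left(\begin{smallmatrix}a&b^\top\\ b&c\end{smallmatrix}\right)$
on $\n_\nu\oplus\n_\tau$. By uniqueness in \eqref{riccati}, $a$ and $c$
are even in $\xi$, while $b$ is odd.

\begin{lemma}\label{taylor}
Assume that Huygens' principle holds.

\noindent{\rm(a)} Let $U\in\n_\nu$ or $U\in\n_\tau$, and let
$f(\xi)=\langle R(\xi)U,U\rangle$. Then $f_4=\frac14|\xi|^2f_2$ on every
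eigenspace of the quadratic form $f_2$.

\noindent{\rm(b)} If $c_2$ is a multiple of $|\xi|^2\operatorname{Id}$,
then $c_4=\frac14|\xi|^2c_2$ and $b_3=0$.
\end{lemma}

\begin{proof}
Let $\varphi\ne0$ be a real homogeneous polynomial of degree $j\ge3$. We
first observe that
\begin{equation}\label{model}
\varphi(\eta)-\tfrac w2\,|\eta|^2\quad\text{has a real fold.}
\end{equation}
Indeed, let $\eta$ maximize $|\varphi|$ on the unit sphere, say with
$\varphi(\eta)>0$. Then $\eta$ is an eigenvector of the Hessian of
$\varphi$, with eigenvalue $j(j-1)\varphi(\eta)$. The other eigenvalues
are at most $j\varphi(\eta)$, and $\partial_\eta^3\varphi\ne0$. So there
is a fold at $\eta$, for $w=j(j-1)\varphi(\eta)$.

(a) Let $\mathfrak e$ be an eigenspace, on which $f_2=\alpha|\xi|^2$.
Put $\tilde f=f+2\alpha g$. Then $\tilde f_2=f_2-\alpha|\xi|^2$ has
kernel $\mathfrak e$, and $\tilde f_4=f_4-\frac\alpha4|\xi|^4$.
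Substitute $\xi=\delta\eta+\delta^2\eta'$, with $\eta\in\mathfrak e$ and
$\eta'\perp\mathfrak e$. Up to terms independent of $\xi$,
\[
\delta^{-4}(\tilde f+\delta^2w\,g)\longrightarrow
\tilde f_4(\eta)-\tfrac w2|\eta|^2+\tilde f_2(\eta')\qquad(\delta\to0).
\]
If $\tilde f_4$ were nonzero on $\mathfrak e$, the limit would have a
real fold by \eqref{model}. This would contradict Lemma \ref{nofold}.

(b) The first assertion follows from (a). Let $U_1\in\n_\nu$ and
$U_2\in\n_\tau$, and write
$\langle c_2U_2,U_2\rangle=\alpha|\xi|^2$. Then
$\langle cU_2,U_2\rangle+2\alpha g$ is constant up to
$\mathrm O(|\xi|^6)$. Take $U=\delta^2U_1+U_2$ and $\xi=\delta\eta$. Up
to terms affine in $\xi$,
\[
\delta^{-5}\bigl\{\langle RU,U\rangle+(2\alpha+\delta^3w)\,g\bigr\}
\longrightarrow2\,\langle b_3(\eta)U_1,U_2\rangle-\tfrac w2|\eta|^2 .
\]
We conclude again by \eqref{model} and Lemma \ref{nofold}.
\end{proof}

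We return to the normalization in which the largest exponent is $1$.

\begin{theorem}\label{main}
Let $S$ be a solvable group of rank one and of Iwasawa type. The
equation \eqref{wave} obeys Huygens' principle on $S$ if and only if
$\kappa=Q^2/4$, $k$ is even, $D=\frac12$ on $\vv$, and \eqref{H} holds.
\end{theorem}

\begin{proof}
Condition \eqref{H} makes $J_\omega$ invertible, hence $m$ even. So the
conditions are sufficient, by Theorem \ref{twostep}. Conversely, assume
Huygens' principle.

We shall use twice the following computation, in which $s=|\xi|^2$. Let
$\mu>0$, and let $\mathsf y$ and $\mathsf B$ be even matrix series in
$\xi$ such that
\[
g\,\vartheta\mathsf y+\mathsf y^2-2\mu g\,\mathsf y+\mathsf B=0,\qquad
\mathsf y(0)=2\mu,\qquad\mathsf B(0)=0 .
\]
Comparing terms of degree $2$ and $4$, we get
\begin{align}
(2+2\mu)\,\mathsf y_2&=-2\mu^2s-\mathsf B_2,\label{deg2}\\
(4+2\mu)\bigl(\mathsf y_4-\tfrac s4\,\mathsf y_2\bigr)
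&=-\frac{(\mathsf B_2-2\mu s)\,(\mathsf B_2-\mu(1-\mu)s)}{(2+2\mu)^2}-\mathsf B_4 .
\label{deg4}
\end{align}

\emph{Step 1.} Let $\nu<1$ be an exponent. Apply Lemma \ref{taylor} with
$\n_1=\z$. Here $\uu=\n_\nu$ and $E=0$, so the computation applies with
$\mathsf y=R$, $\mu=\nu$ and $\mathsf B=-J_\xi^2$.

Let $\sigma^2$ be the maximum or the minimum of $|J_\xi U|^2$ over unit
vectors $\xi\in\z$ and $U\in\n_\nu$. At an extremal pair,
$-J_\xi^2U=\sigma^2U$. By \eqref{deg2}, $\xi$ is moreover an eigenvector
of the quadratic form $\langle R_2U,U\rangle$. Lemma \ref{taylor}.a and
\eqref{deg4} yield
\[
\sigma^2\in\{\,2\nu,\ \nu(1-\nu)\,\}.
\]
In particular $J_\xi:\n_\nu\to\n_{1-\nu}$ is injective for $\xi\ne0$.
So $1-\nu$ is an exponent, and the same conclusions hold for it. Hence
$J_\xi$ is invertible on $\vv$, with the same singular values on
$\n_\nu$ and on $\n_{1-\nu}$. If $\nu\ne\frac12$, the only common
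element of $\{2\nu,\nu(1-\nu)\}$ and $\{2(1-\nu),\nu(1-\nu)\}$ is
$\nu(1-\nu)$. Therefore
\begin{equation}\label{rigid}
|J_\zeta U|^2=\nu(1-\nu)\,|\zeta|^2\,|U|^2
\qquad(\zeta\in\z,\ U\in\n_\nu,\ \nu\ne\tfrac12).
\end{equation}

\emph{Step 2.} Suppose that $D\ne\frac12$ on $\vv$. By Step 1, there is
an exponent $\mu_0\in(\frac12,1)$. Divide $D$ and the bracket by
$\mu_0$. The exponents $1-\mu_0$, $\mu_0$, $1$ become $\nu$, $1$,
$\tau$, where $\tau=1/\mu_0<2$ and $\nu=\tau-1$. So Lemma \ref{taylor}
applies again, now with $\n_\tau=\z$. After this rescaling,
\eqref{rigid} for the exponent $\mu_0$ reads
\[
EE^\top=\nu\,s\operatorname{Id}\qquad\text{on }\n_\tau .
\]
Two blocks of \eqref{riccati} are
\begin{align*}
g\,\vartheta b+ba+cb-(\nu+\tau)\,g\,b+cE&=0,\\
g\,\vartheta c+c^2-2\tau g\,c+bb^\top&=0 .
\end{align*}
As $a(0)=2\nu$ and $c(0)=2\tau$, the first equation gives $b_1=-E$. The
second one has the form considered above, with $\mathsf y=c$, $\mu=\tau$
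and
\[
\mathsf B_2=\nu s,\qquad\mathsf B_4=b_1b_3^\top+b_3b_1^\top .
\]
By \eqref{deg2}, $c_2$ is a multiple of $s\operatorname{Id}$. By Lemma
\ref{taylor}.b, both $\mathsf B_4$ and the left hand side of
\eqref{deg4} vanish. Hence
\[
0=(\nu-2\tau)\bigl(\nu-\tau(1-\tau)\bigr)=-(\tau+1)^2(\tau-1),
\]
which is absurd.

\emph{Step 3.} So $S$ is a two-step group, and $m$ is even by Step 1. By
Lemma \ref{hadamard}, $\kappa=Q^2/4$ and $n=m+k+1$ is odd, so $k$ is
even. Theorem \ref{twostep} gives \eqref{H}.
\end{proof}

Finally, the spaces treated in \cite{N,AMPS} are singled out by the
Einstein condition. This follows at once from Theorem \ref{main} and
\eqref{ric}.

\begin{corollary}
Let $S$ be an Einstein solvable group of rank one and of Iwasawa type.
Then \eqref{wave} obeys Huygens' principle for some $\kappa$ if and only
if $S$ is homothetic to a real hyperbolic space or a Damek--Ricci space
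of odd dimension.
\end{corollary}

\end{document}
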